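\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}

\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{rmk}[lma]{Remark}
\newtheorem{ntn}[lma]{Notation}
\newtheorem{qst}[lma]{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\Bdd}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}

\title[Convoluters that are not pseudomeasures]{Convoluters that are not pseudomeasures, and applications}
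\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 43A15, 47L10; Secondary: 20F65, 43A45, 46L10.}

\keywords{$L^p$-operator algebra, convoluter, pseudomeasure, bicommutant theorem, cube complex, spectral synthesis, Cartan subalgebra}


\begin{document}

\begin{abstract}
We construct a discrete group $G$ and a function on $G$ that acts boundedly by convolution on $\ell^p(G)$ for all $p\in(1,\infty)$, but which for $p\neq2$ is not a weak* limit of finitely supported convolution operators. Thus $PM_p(G)\neq CV_p(G)$. This solves Herz's convoluters and pseudomeasures problem in the negative, and shows that the bicommutant theorem fails for the reduced group $L^p$-operator algebra $F^p_\lambda(G)$. The group can be taken finitely presented. The hypothesis $p\neq2$ is used only once, through a quantitative form of the fact that reduced group $L^p$-operator algebras have trivial $C^*$-core.

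For $p=2$, the same construction gives a subset of a discrete group that is not a set of spectral synthesis for the Fourier algebra, and a weak*-closed bimodule over a Cartan subalgebra of a II$_1$ factor that is not determined by its support.
\end{abstract}

\maketitle

%==========================================================================
\section{Introduction}

Let $G$ be a locally compact group and let $p\in(1,\infty)$. The left regular representation on $L^p(G)$ gives rise to three $L^p$-operator algebras
\[
F^p_\lambda(G)\subseteq PM_p(G)\subseteq CV_p(G).
\]
The first is the norm closure of $L^1(G)$ in $\Bdd(L^p(G))$. The second, the algebra of \emph{$p$-pseudomeasures}, is its weak* closure. The third, the algebra of \emph{$p$-convoluters}, consists of all bounded operators that commute with right translations, and it is the bicommutant of the other two \cite{DS}. For $p=2$, von Neumann's bicommutant theorem gives $PM_2(G)=CV_2(G)$.

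Whether $PM_p(G)=CV_p(G)$ for all $G$ and $p$ is a problem that goes back to the work of Herz in the early 1970s; see \cite{DS} and the introduction of \cite{GT}. It asks whether every translation invariant operator on $L^p(G)$ can be approximated by linear combinations of translations. Herz proved this for amenable groups \cite{Her73}. It also holds for groups with the approximation property of Haagerup and Kraus, by work of Cowling \cite{Cow} and of Daws and Spronk \cite{DS}, and more generally for groups with the $p$-approximation property, by work of Vergara \cite{Ver}. Groups without these properties exist \cite{LS,Ver}, but to our knowledge no group has been shown to satisfy $PM_p(G)\neq CV_p(G)$ for any $p$. We give such a group.

\begin{thmintro}[See Theorem~\ref{thm:main} and Corollary~\ref{cor:fp}]
\label{thmA}
There are a countable, torsion-free, discrete group $G$ and a function $t\colon G\to\RR$ such that
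\[
t\in CV_p(G)\setminus PM_p(G)\quad\text{for every } p\in(1,\infty)\setminus\{2\}.
\]
There is also a finitely presented group carrying such a function.
\end{thmintro}

Any proof has to use a feature of $\ell^p$ that Hilbert spaces lack. Our starting point is the work of Choi, Gardella and Thiel \cite{CGT} on $C^*$-cores. They show that for $p\neq2$, the only hermitian elements in the reduced $L^p$-operator algebra of a discrete group are the real scalars. In their setting this is a limitation, since it makes the Weyl groupoid of a group algebra trivial. Here it is the main tool. In quantitative form, it says that the canonical trace of $F^p_\lambda(\ZZ)$ is the center of a complex disc of states (Lemma~\ref{lma:Riesz}). Products of such states are Riesz products that depend \emph{analytically} on their parameters, and their terms of degree one can therefore be extracted at a cost that does not depend on the number of factors.

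The construction of $G$ and $t$ does not involve $p$, and it has consequences for $p=2$ as well. The first concerns the Fourier algebra $A(G)$. The condition that $u\in\overline{uA(G)}$ for all $u\in A(G)$ goes back to Eymard \cite{Eym}. For discrete groups it is equivalent to spectral synthesis for all subsets \cite{KL}. We are not aware of an earlier example in which it fails.

\begin{thmintro}[See Theorem~\ref{thm:synthesis}]
\label{thmB}
There are a countable discrete group $G$, a subset $E\subseteq G$, and an element of the group von Neumann algebra $L(G)$ that is supported on $E$ but does not lie in the weak*-closed span of $\lambda(E)$. Moreover, some $u\in A(G)$ satisfies $u\notin\overline{uA(G)}$.
\end{thmintro}

The second concerns the spectral theorem for bimodules of Muhly, Saito and Solel \cite{MSS}, which asserts that every weak*-closed bimodule over a Cartan subalgebra consists of all the operators supported on some subset of the associated equivalence relation. Its proof is known to have a gap. Cameron, Pitts and Zarikian \cite{CPZ} proved a version for the Bures topology and left the original statement open.

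\begin{thmintro}[See Corollary~\ref{cor:Cartan}]
\label{thmC}
There is a II$_1$ factor with separable predual and a Cartan subalgebra for which the spectral theorem for bimodules fails.
\end{thmintro}

We outline the proof of Theorem~\ref{thmA}. The group $G$ contains disjoint finite sets $E_n$ such that the functionals
\[
a\mapsto(-81)^{-n}\sum_{g\in E_n}a(g)
\]
form a Cauchy sequence in the dual of $CV_p(G)$ for $p\neq2$. Their limit is weak*-continuous and vanishes on $PM_p(G)$. The function $t$ is constant on each $E_n$, and is normalized so that each of these functionals takes the value $1$ on it.

We obtain $G$ as a semidirect product $N\rtimes\Gamma$. The group $\Gamma$ is the fundamental group of a cube complex made of tori of growing dimension, each of which mixes edges of two consecutive levels in a pseudorandom pattern. The tori give the Cauchy estimate, and the pattern makes consecutive levels of $t$ cancel on each torus. The group $N$ is a right-angled Artin group whose generators are attached to the hyperplanes. It spreads $t$ over many more group elements, which keeps the contributions of different tori from adding up.

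Several ideas are borrowed. Telescoping sequences of functionals are used in Enflo's solution of the approximation problem \cite{Enf} and, for groups, by Lafforgue and de la Salle \cite{LS}, whose comparison of averages through a spectral gap is the model for our tori. Building a group around a sequence of expanding graphs follows Gromov \cite{Gro} and Osajda \cite{Osa}. Herz \cite{Her76} used tensor powers to amplify a small difference between $\ell^p$-norms. The decomposition in Section~\ref{sec:bounded} is a variant of the one behind Khintchine inequalities for graph products \cite{CKL}.

%==========================================================================
\section{Functionals on \texorpdfstring{$L^p$}{Lp}-convolution algebras}

All groups are discrete. Given $p\in(1,\infty)$, we write $p'$ for the conjugate exponent, and we set $p^*=\max\{p,p'\}$.

\begin{pgr}
\label{pgr:matrices}
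For a matrix $M$ whose rows and columns are indexed by a set $\Omega$, let $\|M\|_p\in[0,\infty]$ be its norm as an operator on $\ell^p(\Omega)$. Thus $\|M\|_1$ and $\|M\|_\infty$ are the suprema of the absolute column sums and of the absolute row sums. We will use the following elementary facts.
\begin{enumerate}
\item[(M1)] We have $\|M\|_p\leq\|M\|_1^{1/p}\|M\|_\infty^{1/p'}$.
\item[(M2)] Compressing $M$ to a subset of $\Omega$ does not increase its norm. Neither does deleting all entries outside the diagonal blocks of a partition of $\Omega$.
\item[(M3)] If a block matrix has at most one nonzero block in each row and each column, then its norm is the supremum of the norms of its blocks.
\end{enumerate}
\end{pgr}

\begin{pgr}
\label{pgr:CV}
Let $G$ be a group. For $a\colon G\to\CC$, set $M_a(g,h)=a(g^{-1}h)$. Inversion in $G$ conjugates $M_a$ to the matrix of left convolution by $a$. We therefore identify $CV_p(G)$ with the space of functions $a$ for which $\|a\|_{CV_p}:=\|M_a\|_p$ is finite. Then $PM_p(G)$ is the weak* closure of the space $C_c(G)$ of finitely supported functions.

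Every $u\in C_c(G)$ defines a weak*-continuous functional on $CV_p(G)$ by $\langle a,u\rangle=\sum_g a(g)u(g)$. We denote the norm of this functional by $\|u\|_{p,*}$.
\end{pgr}

\begin{lma}
\label{lma:criterion}
Let $(u_n)_n$ be a sequence in $C_c(G)$ with pairwise disjoint supports and with $\sum_n\|u_{n+1}-u_n\|_{p,*}<\infty$. Then $\langle a,u_n\rangle\to0$ for every $a\in PM_p(G)$.
\end{lma}
\begin{proof}
The space $CV_p(G)$ is weak*-closed in $\Bdd(\ell^p(G))$, so it is a dual space, and its weak*-continuous functionals form a norm-closed subspace of its dual. Hence $(u_n)_n$ converges to a weak*-continuous functional. Since the supports are disjoint, the limit vanishes on $C_c(G)$, and thus on $PM_p(G)$.
\end{proof}

For a finite set $I$, let $\calP_p(\ZZ^I)$ be the convex hull of the functions
\begin{equation}
\label{eq:coefficient}
\varphi(y)=\sum_{x\in\ZZ^I}\eta(x)\xi(x+y),
\end{equation}
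where $\xi$ and $\eta$ are finitely supported unit vectors in $\ell^p(\ZZ^I)$ and $\ell^{p'}(\ZZ^I)$, respectively. The next lemma is the source of the restriction $p\neq2$ in Theorem~\ref{thmA}.

\begin{lma}
\label{lma:Riesz}
Let $p\in(1,\infty)\setminus\{2\}$. There is $r_p>0$ such that, for every finite set $I$ and every $(\zeta_k)_k\in\TT^I$, the function
\[
y\mapsto\prod_{k\in I}(\delta_0+r_p\zeta_k\delta_1)(y_k)
\]
belongs to $\calP_p(\ZZ^I)$.
\end{lma}
\begin{proof}
By taking tensor products, it suffices to treat the group $\ZZ$. For $\alpha,\beta>0$ with $\alpha^p+\beta^p=1$, set $r_+=\alpha^{p-1}\beta$ and $r_-=\alpha\beta^{p-1}$. Since $r_+/r_-=(\alpha/\beta)^{p-2}$ and $p\neq2$, we can choose $\alpha$ and $\beta$ so that $r_+>r_-$.

Let $\zeta\in\TT$. The unit vectors $\xi=\alpha\delta_0+\beta\zeta\delta_1$ and $\eta=\alpha^{p-1}\delta_0+\beta^{p-1}\overline{\zeta}\delta_1$ give the first of the functions
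\[
\delta_0+r_+\zeta\delta_1+r_-\overline{\zeta}\delta_{-1}
\quad\text{and}\quad
\delta_0-r_-\zeta\delta_1-r_+\overline{\zeta}\delta_{-1}.
\]
Exchanging $\alpha$ with $\beta$ and replacing $\zeta$ by $-\zeta$ gives the second. Their convex combination with weights proportional to $r_+$ and $r_-$ is $\delta_0+(r_+-r_-)\zeta\delta_1$. We take $r_p=r_+-r_-$.
\end{proof}

\begin{rmk}
Let $p\neq2$, let $a\in CV_p(G)$, and let $g\in G$ have infinite order. By Lemma~\ref{lma:Riesz}, the numerical range of $a$ contains the disc with center $a(1)$ and radius $r_p|a(g)|$. For torsion-free groups, this is a quantitative form of the triviality of the $C^*$-core of $F^p_\lambda(G)$, proved in \cite[Section~2]{CGT}.
\end{rmk}

%==========================================================================
\section{Cubical tori with two kinds of edges}

In this section we describe the building blocks of our complex. Given a finite set $C$, we equip $\RR^C$ with its standard cubical structure. We denote the standard basis by $(\epsilon_c)_{c\in C}$, and we orient edges from $x$ to $x+\epsilon_c$.

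\begin{dfn}
\label{dfn:torus}
Let $q$ be a prime power and set $V=\FF_q^2$. Let $C$ be the set of pairs $c=(v_c,f_c)$, where $v_c\in V$ and $f_c\colon V\to\FF_q$ is an affine function, possibly constant. Thus $|C|=q^5$. Define a surjective homomorphism $\pi\colon\ZZ^C\to V$ by $\pi(\epsilon_c)=v_c$, and set
\[
\Theta_q=\RR^C/\ker(\pi).
\]
This is a cube complex with vertex set $V$, and with one edge from $v$ to $v+v_c$ for each $(v,c)\in V\times C$. We call this edge \emph{lower} if $f_c(v)=0$, and \emph{upper} otherwise. Its \emph{weight} is
\[
m(v,c)=\begin{cases}1,&\text{if } f_c(v)=0,\\ -1/(q-1),&\text{if } f_c(v)\neq0.\end{cases}
\]
\end{dfn}

At every vertex, exactly $q^4$ lower edges and $(q-1)q^4$ upper edges begin, and the same numbers end. In total, $\Theta_q$ has $q^6$ lower edges and $(q-1)q^6$ upper edges.

For $c\in C$, let $D_c$ be the matrix on $\ZZ^C$ whose nonzero entries are $D_c(x,x+\epsilon_c)=m(\pi(x),c)$. The two kinds of edges cancel in the following strong sense.

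\begin{prp}
\label{prp:cancellation}
Let $(Z_c)_{c\in C}$ be matrices on a set $\Omega$ with $\|Z_c\|_1\leq1$ and $\|Z_c\|_\infty\leq1$, which act on $\ell^2(\Omega)$ as commuting normal operators. Then
\[
\Big\|\sum_{c\in C}Z_c\otimes D_c\Big\|_p\leq2q^{4-1/p^*}
\]
for every $p\in(1,\infty)$.
\end{prp}
\begin{proof}
Set $D=\sum_cZ_c\otimes D_c$. By the count above, $\|D\|_1$ and $\|D\|_\infty$ are at most $2q^4$. By the Riesz--Thorin theorem, it suffices to show that $\|D\|_2\leq2q^{7/2}$.

Let $U_c$ be the shift on $\ZZ^C$ with $U_c(x,x+\epsilon_c)=1$, and let $B_c$ be the matrix on $V$ whose nonzero entries are $B_c(v,v+v_c)=m(v,c)$. Then $D_c$ is the compression of $U_c\otimes B_c$ to the graph of $\pi$. The operators $Z_c\otimes U_c$ are commuting normal contractions, so the spectral theorem gives
\[
\|D\|_2\leq\sup\Big\{\Big\|\sum_c\zeta_cB_c\Big\|_2:\zeta_c\in\CC,\ |\zeta_c|\leq1\Big\}.
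\]

Write $m(v,c)=\mu(f_c(v))$. The function $\mu$ on $\FF_q$ has mean $0$ and mean square $1/(q-1)$. The values of a uniformly random affine function at two distinct points are independent and uniformly distributed. Summing over all $q^3$ affine functions, we get
\[
\sum_f\mu(f(v))\mu(f(v'))=\delta_{v,v'}\frac{q^3}{q-1}.
\]
For unit vectors $\xi,\eta\in\ell^2(V)$ and $|\zeta_c|\leq1$, the Cauchy--Schwarz inequality now gives
\begin{align*}
\Big|\sum_c\zeta_c\sum_v\eta(v)m(v,c)\xi(v+v_c)\Big|^2
&\leq q^5\sum_{v'\in V}\sum_f\Big|\sum_v\mu(f(v))\eta(v)\xi(v+v')\Big|^2\\
&=\frac{q^8}{q-1}\sum_{v,v'}|\eta(v)|^2|\xi(v+v')|^2=\frac{q^8}{q-1}.
\end{align*}
This is at most $4q^7$, as required.
\end{proof}

%==========================================================================
\section{Construction of the group}
\label{sec:group}

We first fix the numerical data. From now on, the \emph{level} $n$ ranges over the integers $n\geq100$.

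\begin{ntn}
\label{ntn:parameters}
Let $q_n$ be the smallest power of $3$ with $q_n\geq2^{n/8}$, and let $b_n$ be the largest power of $2$ with $b_n\leq2^{n/2}/n^2$. Then $q_n^7\leq2^n$, $b_n\geq1$, and $b_{n+1}/b_n\in\{1,2\}$. Since $q_n$ is odd, we can define positive integers by
\[
L_n=\frac{(q_n-1)b_n}{b_{n+1}},\qquad j_{100}=1,\qquad j_{n+1}=L_nj_n.
\]
We have $n^2\leq q_n^4/b_n\leq162n^2$ and $L_n\to\infty$. Hence, for every $\varepsilon>0$,
\begin{equation}
\label{eq:parameters}
\frac{b_n}{q_n^4}\leq\frac1{n^2},\qquad
\sup_n\frac{q_n^{4-\varepsilon}}{b_n}<\infty,\qquad
\sum_n81^nj_n^{-\varepsilon}<\infty.
\end{equation}
Choose pairwise disjoint finite sets $S_n$ and $\calT_n$ with
\[
|S_n|=81^nb_n\quad\text{and}\quad|\calT_n|=81^{n+1}b_nq_n^{-6}.
\]
The second number is an integer because $q_n^6$ is a power of $3$ smaller than $81^n$. Set $S=\bigcup_nS_n$ and $\calT=\bigcup_n\calT_n$.
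\end{ntn}

The elements of $S$ will be edge labels, and those of $\calT$ will index tori. The next lemma decides which labels appear in which torus. Its proof is a switching argument in the style of Erd\H{o}s and Sachs \cite{ES}.

\begin{lma}
\label{lma:graph}
There is a simple bipartite graph $\Delta$ on $S\sqcup\calT$, without cycles of length $4$ or $6$, such that the following hold for all $n$.
\begin{enumerate}
\item Each $\theta\in\calT_n$ has $q_n^6$ neighbors in $S_n$, has $(q_n-1)q_n^6$ neighbors in $S_{n+1}$, and has no other neighbors.
\item Each element of $S_n$ has $81$ neighbors in $\calT_n$, and each element of $S_{n+1}$ has $L_n$ neighbors in $\calT_n$.
\end{enumerate}
\end{lma}
\begin{proof}
The degrees are consistent, since
\[
81|S_n|=q_n^6|\calT_n|\quad\text{and}\quad L_n|S_{n+1}|=(q_n-1)q_n^6|\calT_n|.
\]
We add the layers $S_{100},\calT_{100},S_{101},\ldots$ one at a time. Call a cycle \emph{short} if its length is at most $6$, where a double edge counts as a cycle of length $2$. Suppose that the graph built so far has no short cycles, and that the next layer is $\calT_n$ or $S_{n+1}$. Join it to the previous layer by any family $R$ of edges with the required degrees, allowing multiple edges. Then $|R|\geq81^n$, and all degrees in the current graph are at most $2^n$.

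Suppose that there is a short cycle. Let $\ell$ be the minimal length of a cycle, and choose $xx'\in R$ on a cycle of length $\ell$, with $x'$ in the new layer. At most $4\cdot(2^n)^6<81^n$ edges have an endpoint within distance $5$ of $\{x,x'\}$. Choose $yy'\in R$ that is not one of these, with $y'$ in the new layer, and replace $xx'$ and $yy'$ by $xy'$ and $yx'$. This preserves the degrees.

No cycle of length at most $\ell$ is created. Indeed, if such a cycle used exactly one of the two new edges, then the rest of it would be an old path of length at most $5$ from $\{x,x'\}$ to $\{y,y'\}$. If it used both, then for the same reason one of its two remaining arcs would join $x$ to $x'$, and together with $xx'$ this arc would be an old cycle of length less than $\ell$. Since a cycle of length $\ell$ is destroyed, the triple counting cycles of lengths $2$, $4$ and $6$ decreases lexicographically. After finitely many switches there are no short cycles.
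\end{proof}

\begin{dfn}
\label{dfn:Y}
For $\theta\in\calT_n$, let $\Theta_\theta$ be a copy of $\Theta_{q_n}$. Label its lower edges bijectively by the neighbors of $\theta$ in $S_n$, and its upper edges bijectively by the neighbors of $\theta$ in $S_{n+1}$. Let $Y$ be the cube complex obtained from $\bigsqcup_{\theta\in\calT}\Theta_\theta$ by identifying all vertices, and by identifying edges that have the same label, preserving orientations. We write $\Gamma$ for the fundamental group of $Y$, and $X$ for its universal cover.
\end{dfn}

\begin{pgr}
\label{pgr:cubes}
A cube complex is \emph{nonpositively curved} if its vertex links are flag simplicial complexes. A combinatorial map between such complexes is a \emph{local isometry} if it embeds each vertex link as a full subcomplex. The universal cover $X$ of a connected, nonpositively curved cube complex $Y$ is a CAT(0) cube complex, and it has the following standard properties; see \cite[Section~4]{Sag} and \cite{Wis}, and the appendices of \cite{Lea} for complexes of infinite dimension.
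\begin{enumerate}
\item[(C1)] The $1$-skeleton of $X$ is a simple graph, and $\pi_1(Y)$ is torsion-free.
\item[(C2)] A local isometry from a connected complex to $Y$ lifts to an embedding of its universal cover onto a convex subcomplex of $X$. A hyperplane of $X$ that meets a convex subcomplex $Q$ meets it in a single hyperplane of $Q$.
\item[(C3)] Hyperplanes are simply connected. The intersection of two crossing hyperplanes is connected. Finitely many pairwise crossing hyperplanes cross in a common cube.
\item[(C4)] Two distinct edges with a common vertex are dual to distinct hyperplanes. If these hyperplanes cross, then the two edges span a square.
\end{enumerate}
\end{pgr}

\begin{lma}
\label{lma:NPC}
The complex $Y$ is nonpositively curved, and each map $\Theta_\theta\to Y$ is a local isometry.
\end{lma}
\begin{proof}
The vertices of the link of $Y$ are the initial and terminal half-edges of the edges $s\in S$. Each of them occurs at most once in a given torus, so the vertex links of the tori embed. A simplex of positive dimension in the link of $Y$ is a corner of a cube in some $\Theta_\theta$, and its vertices carry distinct labels, all adjacent to $\theta$ in $\Delta$.

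Let $h_0,\ldots,h_k$, with $k\geq1$, be half-edges that are pairwise joined in the link. Since $\Delta$ has no $4$-cycles, any two of their labels have exactly one common neighbor. Since $\Delta$ has no $6$-cycles, this neighbor $\theta$ is the same for all pairs. Thus the $h_i$ are pairwise joined in $\Theta_\theta$. They are therefore based at one vertex of $\Theta_\theta$ and have distinct coordinate directions, so they span exactly one simplex. This shows that the link is simplicial and flag, and that the links of the tori are full subcomplexes.
\end{proof}

\begin{pgr}
\label{pgr:flats}
We identify the vertices of $X$ with $\Gamma$, acting on the left. The edges of $X$ are the pairs $e=(\gamma,s)\in\Gamma\times S$, where $e$ goes from $\gamma$ to $\gamma s$. We call $s(e)=s$ the \emph{label} of $e$, and we say that $e$ has level $n(e)=n$ if $s\in S_n$. The hyperplane dual to $e$ is denoted by $w(e)$.

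For $\theta\in\calT_n$, a \emph{flat of type $\theta$} and level $n$ is the image of a lift $\RR^C\to X$ of $\Theta_\theta\to Y$. By (C2), it is a convex copy of $\RR^C$. Its lower edges have level $n$, and its upper edges have level $n+1$. Two lifts whose images share an edge differ by a translation in $\ker(\pi)$, because no label is repeated in $\Theta_\theta$. It follows that an edge with label $s$ lies in exactly one flat of type $\theta$ for each neighbor $\theta$ of $s$, and that every cube of dimension at least $2$ lies in exactly one flat.

Let $\calF$ be the following bipartite graph. Its nodes are the edges $e$ of $X$, and the pairs $(Q,w)$ consisting of a flat $Q$ and a hyperplane $w$ that meets $Q$. We join $e$ to $(Q,w(e))$ whenever $e\subseteq Q$. The level of $(Q,w)$ is that of $Q$.
\end{pgr}

\begin{lma}
\label{lma:geometry}
The following statements hold.
\begin{enumerate}
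\item If two hyperplanes $w$ and $w'$ cross, then all the squares in which they cross lie in a single flat $Q(w,w')$.
\item Let $\calA$ be a finite set of at least two pairwise crossing hyperplanes. Then $Q(w,w')$ is the same flat $Q(\calA)$ for all distinct $w,w'\in\calA$, and the members of $\calA$ are dual to distinct coordinate directions of this flat.
\item The graph $\calF$ is a forest.
\end{enumerate}
\end{lma}
\begin{proof}
(1) The vertices of the connected complex $w\cap w'$ are the centers of the squares in question. Two adjacent vertices correspond to faces of a common $3$-cube, and hence to squares in the same flat.

(2) By (C3), the members of $\calA$ cross in a common cube, and this cube lies in a flat.

(3) Fix a hyperplane $w$. Its vertices are the midpoints of the edges dual to it, and each of its cells of positive dimension lies in exactly one flat. Thus $w$ is obtained from its vertex set by attaching the contractible complexes $w\cap Q$ along their vertices. It is therefore homotopy equivalent to the part of $\calF$ that belongs to $w$. This part is a tree, since $w$ is simply connected.
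\end{proof}

We now attach finite sets of letters to the nodes of $\calF$.

\begin{prp}
\label{prp:letters}
There are a countable $\Gamma$-set $J$, an equivariant map $k\mapsto w(k)$ from $J$ to the set of hyperplanes, and an equivariant family of subsets $J_\nu\subseteq J$, indexed by the nodes $\nu$ of $\calF$ and covering $J$, with the following properties.
\begin{enumerate}
\item If $\nu$ has level $n$, then $|J_\nu|=j_n$. We have $w(k)=w(e)$ for $k\in J_e$, and $w(k)=w$ for $k\in J_{Q,w}$.
\item If $e$ is a lower edge of a flat $Q$, then $J_e=J_{Q,w(e)}$.
\item If $e$ has level $n+1$, then $J_e$ is the disjoint union of the sets $J_{Q,w(e)}$, where $Q$ ranges over the $L_n$ flats of level $n$ that contain $e$.
\end{enumerate}
\end{prp}
\begin{proof}
For $s\in S_{n+1}$, enumerate the neighbors $\theta\in\calT_n$ of $s$ by numbers $o(\theta,s)\in\{0,\ldots,L_n-1\}$. For adjacent $s\in S_n$ and $\theta\in\calT_n$, set $o(\theta,s)=0$. Consider all pairs $(\nu,i)$, where $\nu$ is a node of some level $n$ and $1\leq i\leq j_n$. Whenever $Q$ has type $\theta\in\calT_n$ and $e\subseteq Q$, identify
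\[
\big((Q,w(e)),i\big)\quad\text{with}\quad\big(e,\,i+o(\theta,s(e))j_n\big)
\]
for $1\leq i\leq j_n$. Let $J$ be the quotient, and let $J_\nu$ be the image of the pairs over $\nu$. The identifications are $\Gamma$-equivariant and preserve the hyperplane.

It remains to check that distinct pairs over the same node are not identified. A shortest chain of identifications between two such pairs would project to a closed walk in the forest $\calF$, and this walk would have to backtrack. Along each edge of $\calF$ the identification is a partial bijection, so the chain would backtrack as well. This contradicts minimality.
\end{proof}

For a flat $Q$, set $J_Q=\bigcup_wJ_{Q,w}$. By Proposition~\ref{prp:letters}, we have
\begin{equation}
\label{eq:JeJQ}
J_e\cap J_Q=J_{Q,w(e)}\quad\text{for every edge } e\subseteq Q.
\end{equation}

\begin{dfn}
\label{dfn:G}
For distinct $k,l\in J$, write $k\sim l$ if either
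\begin{enumerate}
\item $w(k)=w(l)$; or
\item $w(k)$ and $w(l)$ cross, and $k,l\in J_Q$ for $Q=Q(w(k),w(l))$.
\end{enumerate}
Let $N=\langle J\mid kl=lk\text{ for }k\sim l\rangle$ be the associated right-angled Artin group. The relation $\sim$ is $\Gamma$-invariant, and we set
\[
G=N\rtimes\Gamma.
\]
Define finite subsets of $G$ and real numbers by
\[
E_n=\{ks:s\in S_n,\ k\in J_{(1,s)}\}\quad\text{and}\quad t_n=\frac{(-1)^n}{b_nj_n}.
\]
Finally, set $E=\bigcup_nE_n$, and
\[
t=\sum_nt_n\one_{E_n},\qquad u_n=(-81)^{-n}\one_{E_n}.
\]
\end{dfn}

The group $G$ is countable, and it is torsion-free because $N$ and $\Gamma$ are. By (C1), distinct labels are distinct elements of $\Gamma$. Hence the sets $E_n$ are pairwise disjoint, and $|E_n|=81^nb_nj_n$. We record that
\begin{equation}
\label{eq:normalization}
\langle t,u_n\rangle=1\quad\text{and}\quad t_{n+1}=-\frac{t_n}{q_n-1}.
\end{equation}

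%==========================================================================
\section{A bounded convolution operator}
\label{sec:bounded}

The goal of this section is to show that $t$ is a $p$-convoluter for every $p\in(1,\infty)$. We sort the elements of $N$ according to the hyperplanes of their last letters. With respect to this partition, the matrix of $t$ is block diagonal up to a norm-convergent series, and each diagonal block involves essentially one flat.

\begin{pgr}
\label{pgr:RAAG}
For $x\in N$, let $K(x)$ be the set of $k\in J$ such that some shortest word for $x$ ends in $k$ or $k^{-1}$. By the normal form theorem for right-angled Artin groups \cite{HM}, a word is shortest if and only if no sequence of exchanges of adjacent commuting letters produces a cancellation, and any two shortest words for the same element differ by such exchanges. This has the following standard consequences.
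\begin{enumerate}
\item[(N1)] The set $K(x)$ is finite, and $k\sim l$ for all distinct $k,l\in K(x)$.
\item[(N2)] For $k\in J$, the coset $x\langle k\rangle$ contains exactly one element $x_k$ with $k\notin K(x_k)$. Every other element $y$ of this coset satisfies
\[
K(y)=\{k\}\cup\{l\in K(x_k):l\sim k\}.
\]
In particular, $K(x)\setminus\{k\}\subseteq K(x_k)$.
\item[(N3)] If $k\sim l$, then $(x_k)_l=(x_l)_k$.
\end{enumerate}
Set $\calW(x)=\{w(k):k\in K(x)\}$. By (N1), this is a finite set of pairwise crossing hyperplanes. We say that $k\in K(x)$ is \emph{critical} for $x$ if $\calW(x_k)\neq\calW(x)$.
\end{pgr}

\begin{lma}
\label{lma:critical}
Let $x\in N$ and let $w$ be a hyperplane. Then at most one letter $k$ with $w(k)=w$ is critical for $x$.
\end{lma}
\begin{proof}
Suppose that $k$ and $k'$ are two such letters. Since $K(x)\setminus\{k\}\subseteq K(x_k)$ and $w(k')=w(k)$, we have $\calW(x)\subseteq\calW(x_k)$. As $k$ is critical, there is $l\in K(x_k)$ with $w(l)\notin\calW(x)$. In particular, $w(l)\neq w$ and $l\notin K(x)$, so (N2) gives $l\not\sim k$. On the other hand, $l\sim k'$, because both belong to $K(x_k)$. By symmetry, there is $l'\in K(x_{k'})$ with $w(l')\neq w$ and $l'\sim k$.

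By (N2) and (N3), both $l$ and $l'$ lie in $K((x_k)_{k'})$, so $w(l)$ and $w(l')$ are equal or cross. Each of them crosses $w$. Lemma~\ref{lma:geometry}(2) shows that $Q(w,w(l))$ and $Q(w,w(l'))$ are the same flat $Q$. Now $l\sim k'$ gives $l\in J_Q$, and $l'\sim k$ gives $k\in J_Q$. Hence $l\sim k$, a contradiction.
\end{proof}

\begin{thm}
\label{thm:bounded}
For every $p\in(1,\infty)$, the function $t$ belongs to $CV_p(G)$.
\end{thm}
\begin{proof}
Identify $G$ with $N\times\Gamma$ by $(x,\gamma)\mapsto x\gamma$. For $k\in J$, let $R_k$ be the permutation matrix on $N$ with $R_k(x,xk)=1$. We have
\[
(x\gamma)^{-1}(y\gamma')=(\gamma^{-1}x^{-1}y\gamma)(\gamma^{-1}\gamma').
\]
By equivariance of the sets $J_e$, this element lies in $E_n$ if and only if there is an edge $e$ of level $n$ from $\gamma$ to $\gamma'$ and $x^{-1}y\in J_e$. Thus $M_t$ is a block matrix over $\Gamma$ with one nonzero block for each oriented edge $e$ of $X$, namely
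\[
t_{n(e)}\sum_{k\in J_e}R_k.
\]
This block, and any subsum of it, has norm at most $1/b_{n(e)}\leq1$.

Write $M_t=M'+M''$, where $M'$ keeps the entries at the positions $((x,\gamma),(y,\gamma'))$ with $\calW(x)=\calW(y)$, and $M''$ keeps all other entries.

\smallskip
\textbf{Claim~1:} \emph{We have $\|M''\|_p\leq2\sum_n81^nj_n^{-1/p^*}$.}

Fix an edge $e$ of level $n$, and consider a position $(x,xk)$ with $k\in J_e$ and $\calW(x)\neq\calW(xk)$. By (N2), one of $x$ and $xk$ equals $x_k$, and $k$ is critical for the other. All letters in $J_e$ have the same hyperplane. By Lemma~\ref{lma:critical}, the positions for which $k$ is critical for $x$ occur at most once in each row, and they occur at most $j_n$ times in each column. For the positions for which $k$ is critical for $xk$, the same holds with rows and columns exchanged. By (M1), the block of $M''$ at $e$ has norm at most
\[
|t_n|\big(j_n^{1/p}+j_n^{1/p'}\big)\leq2b_n^{-1}j_n^{-1/p^*}.
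\]
By (M3), the same bound holds for the part of $M''$ formed by all edges with a given label $s\in S_n$. Summing over $s$ and using $|S_n|=81^nb_n$ proves the claim.

\smallskip
\textbf{Claim~2:} \emph{We have $\|M'\|_p\leq1+2\sup_nq_n^{4-1/p^*}/b_n$.}

The matrix $M'$ is the direct sum of the compressions $M_\calA$ of $M_t$ to the sets $\{x\in N:\calW(x)=\calA\}\times\Gamma$. Fix $\calA$, and suppose that $\calW(x)=\calW(xk)=\calA$. By (N2), the letter $k$ belongs to $K(x)$ or to $K(xk)$, so $w(k)\in\calA$. If $|\calA|\geq2$, then by (N1) we also have $k\sim l$ for some letter $l$ with $w(l)\in\calA\setminus\{w(k)\}$, and therefore $k\in J_{Q(\calA)}$.

In particular, $M_\emptyset=0$. If $\calA=\{w\}$, then only edges dual to $w$ contribute to $M_\calA$. These edges are pairwise disjoint by (C4), so $\|M_\calA\|_p\leq1$.

Now assume that $|\calA|\geq2$, and let $n$ be the level of $Q=Q(\calA)$. By the above, $M_\calA$ is a compression of the matrix that has the block
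\[
t_{n(e)}\sum_{k\in J_e\cap J_Q}R_k
\]
at each edge $e$ with $w(e)\in\calA$, and no other nonzero blocks. Split this matrix as $M_{\mathrm{in}}+M_{\mathrm{out}}$, according to whether $e$ lies in $Q$ or not. If two distinct edges dual to members of $\calA$ share a vertex, then they span a square by (C4), and this square lies in $Q$ by Lemma~\ref{lma:geometry}. Hence the edges that contribute to $M_{\mathrm{out}}$ are pairwise disjoint, and $\|M_{\mathrm{out}}\|_p\leq1$.

To estimate $M_{\mathrm{in}}$, identify $Q$ with $\RR^C$. We can write $\calA=\{w_c:c\in C'\}$ for some $C'\subseteq C$, where $w_c\cap Q$ is the set of points whose $c$-th coordinate is $h_c+\frac12$, with $h_c\in\ZZ$. Set
\[
Z_c=\frac1{j_n}\sum_{k\in J_{Q,w_c}}R_k\quad\text{for } c\in C',
\]
and $Z_c=0$ for $c\in C\setminus C'$. All the letters that occur here commute with one another, so the matrices $Z_c$ satisfy the hypotheses of Proposition~\ref{prp:cancellation}. By \eqref{eq:JeJQ} and \eqref{eq:normalization}, the block of $M_{\mathrm{in}}$ at an edge dual to $w_c$ is $(-1)^nb_n^{-1}Z_c$ times the weight of that edge.

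Call two points of $\ZZ^C$ equivalent if, for each $c\in C$, their $c$-th coordinates are either equal, or are $h_c$ and $h_c+1$ with $c\in C'$. An edge of $Q$ has equivalent endpoints exactly when it is dual to a member of $\calA$. Thus $M_{\mathrm{in}}$ is the block diagonal part of $(-1)^nb_n^{-1}\sum_cZ_c\otimes D_c$ with respect to this partition. By (M2) and Proposition~\ref{prp:cancellation}, we get $\|M_{\mathrm{in}}\|_p\leq2q_n^{4-1/p^*}/b_n$. This proves the claim.

\smallskip
Both bounds are finite by \eqref{eq:parameters}, so $M_t$ is bounded on $\ell^p(G)$.
\end{proof}

%==========================================================================
\section{Convoluters and pseudomeasures}
\label{sec:main}

We now show that $(u_n)_n$ is a Cauchy sequence for $p\neq2$. The first step is to write $u_{n+1}-u_n$ as a multiple of an average over cubes.

\begin{ntn}
\label{ntn:cube}
Let $Q\cong\RR^C$ be a flat of level $n$, set $d=|C|$, and let $P$ be a $d$-dimensional cube of $Q$. Denote the vertices of $P$ by $\gamma_\sigma$, for $\sigma\in\{0,1\}^C$, in accordance with the coordinates of $Q$. Let $w_c$ be the hyperplane that crosses $P$ in direction $c$, and set
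\[
I=\bigsqcup_{c\in C}J_{Q,w_c}.
\]
For $k\in J_{Q,w_c}$, write $c(k)=c$. The letters in $I$ commute with one another, and we identify the subgroup of $N$ that they generate with $\ZZ^I$. Define $\psi_P\in C_c(G)$ by
\[
\psi_P=2^{-d}\sum_{k\in I}\ \sum_{\sigma:\,\sigma_{c(k)}=0}\delta_{\gamma_\sigma^{-1}k\gamma_{\sigma+\epsilon_{c(k)}}}.
\]
\end{ntn}

\begin{lma}
\label{lma:average}
The function $u_{n+1}-u_n$ equals $2(-1)^{n+1}b_nq_n^{-4}$ times an average of finitely many functions $\psi_P$, where each $P$ is a top-dimensional cube in a flat of level $n$.
\end{lma}
\begin{proof}
Let $\theta\in\calT_n$ and let $s$ be a neighbor of $\theta$. Choose a flat $Q$ of type $\theta$ and an edge $e=(\gamma,s)$ in $Q$, and set
\[
E_{\theta,s}=\{\gamma^{-1}k\gamma s:k\in J_{Q,w(e)}\}.
\]
This set does not depend on the choices, since $\gamma^{-1}Q$ is the unique flat of type $\theta$ that contains $(1,s)$. For a top-dimensional cube $P$ in a flat of type $\theta$, we have
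\[
\psi_P=2^{-d}\sum_{e\subseteq P}\one_{E_{\theta,s(e)}},
\]
where the sum is over the edges of $P$.

Fix one flat of type $\theta$, and let $P$ run through the $q_n^2$ cubes $x+[0,1]^C$, for $x$ in a set of representatives of $\ZZ^C/\ker(\pi)$. The edges of these cubes cover every edge of $\Theta_\theta$ exactly $2^{d-1}$ times. Hence the sum of these functions $\psi_P$ is $\frac12\sum_s\one_{E_{\theta,s}}$, where $s$ ranges over the neighbors of $\theta$.

Now sum over $\theta\in\calT_n$, and apply Proposition~\ref{prp:letters}. For $s\in S_n$, each of the $81$ sets $E_{\theta,s}$ equals $J_{(1,s)}s$. For $s\in S_{n+1}$, the $L_n$ sets $E_{\theta,s}$ partition $J_{(1,s)}s$. We obtain $q_n^2|\calT_n|=81^{n+1}b_nq_n^{-4}$ cubes $P$ with
\[
2\sum_P\psi_P=81\cdot\one_{E_n}+\one_{E_{n+1}}=(-81)^{n+1}(u_{n+1}-u_n),
\]
which gives the result.
\end{proof}

In the setting of Notation~\ref{ntn:cube}, given $\varphi\in C_c(\ZZ^I)$ and $\zeta\in\TT^C$, set
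\[
\Psi_P(\varphi,\zeta)=2^{-d}\sum_{\sigma,\sigma'\in\{0,1\}^C}\ \sum_{y\in\ZZ^I}\zeta^{\sigma-\sigma'}\varphi(y)\,\delta_{\gamma_\sigma^{-1}y\gamma_{\sigma'}},
\]
where $\zeta^\sigma=\prod_c\zeta_c^{\sigma_c}$.

\begin{lma}
\label{lma:Psi}
Let $p\in(1,\infty)$, let $\varphi\in\calP_p(\ZZ^I)$, and let $\zeta\in\TT^C$. Then $\|\Psi_P(\varphi,\zeta)\|_{p,*}\leq1$.
\end{lma}
\begin{proof}
By convexity, we may assume that $\varphi$ is given by unit vectors $\xi$ and $\eta$ as in \eqref{eq:coefficient}. The elements $x\gamma_\sigma\in G$, for $x\in\ZZ^I$ and $\sigma\in\{0,1\}^C$, are pairwise distinct. We can therefore define unit vectors $\widetilde\xi\in\ell^p(G)$ and $\widetilde\eta\in\ell^{p'}(G)$, supported on these elements, by
\[
\widetilde\xi(x\gamma_\sigma)=2^{-d/p}\zeta^{-\sigma}\xi(x)\quad\text{and}\quad
\widetilde\eta(x\gamma_\sigma)=2^{-d/p'}\zeta^{\sigma}\eta(x).
\]
For $a\in CV_p(G)$, we have
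\[
\langle a,\Psi_P(\varphi,\zeta)\rangle=\sum_{g,h\in G}\widetilde\eta(g)\,a(g^{-1}h)\,\widetilde\xi(h),
\]
and the modulus of the right-hand side is at most $\|M_a\|_p$.
\end{proof}

The next bound depends neither on the dimension of $P$ nor on the number of letters.

\begin{prp}
\label{prp:cubeBound}
Let $p\in(1,\infty)\setminus\{2\}$, and let $P$ be a top-dimensional cube in a flat. Then $\|\psi_P\|_{p,*}\leq1/r_p$.
\end{prp}
\begin{proof}
For $z\in\TT$ and $\zeta\in\TT^C$, set
\[
\varphi_{z,\zeta}(y)=\prod_{k\in I}\big(\delta_0+r_pz\zeta_{c(k)}\delta_1\big)(y_k).
\]
This function belongs to $\calP_p(\ZZ^I)$ by Lemma~\ref{lma:Riesz}. It is a polynomial in $z$, and the coefficient of $z$ is $r_p\sum_{k\in I}\zeta_{c(k)}\delta_k$. Moreover, the Haar integral of $\zeta^{\sigma-\sigma'}\zeta_c$ over $\TT^C$ is $1$ if $\sigma'=\sigma+\epsilon_c$, and is $0$ otherwise. Hence
\[
\int_{\TT^C}\int_\TT\overline{z}\,\Psi_P(\varphi_{z,\zeta},\zeta)\,dz\,d\zeta=r_p\psi_P,
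\]
and the result follows from Lemma~\ref{lma:Psi}.
\end{proof}

\begin{thm}
\label{thm:main}
Let $G$ and $t$ be as in Definition~\ref{dfn:G}, and let $p\in(1,\infty)\setminus\{2\}$. Then $t$ belongs to $CV_p(G)$ but not to $PM_p(G)$. In particular, $F^p_\lambda(G)$ is not weak*-dense in its bicommutant in $\Bdd(\ell^p(G))$.
\end{thm}
\begin{proof}
We have $t\in CV_p(G)$ by Theorem~\ref{thm:bounded}. Combining Lemma~\ref{lma:average}, Proposition~\ref{prp:cubeBound} and \eqref{eq:parameters}, we get
\[
\|u_{n+1}-u_n\|_{p,*}\leq\frac{2b_n}{r_pq_n^4}\leq\frac{2}{r_pn^2}.
\]
By Lemma~\ref{lma:criterion}, we have $\langle a,u_n\rangle\to0$ for all $a\in PM_p(G)$. On the other hand, $\langle t,u_n\rangle=1$ for all $n$ by \eqref{eq:normalization}. The last assertion follows because the bicommutant is $CV_p(G)$; see \cite{DS}.
\end{proof}

\begin{cor}
\label{cor:fp}
Let $H$ be a discrete group that contains $G$, and extend $t$ by zero to $H$. Then $t\in CV_p(H)\setminus PM_p(H)$ for every $p\in(1,\infty)\setminus\{2\}$. The group $H$ can be chosen finitely presented.
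\end{cor}
\begin{proof}
The matrix of $t$ on $H$ is a direct sum of copies of its matrix on $G$, one for each left coset, so $t\in CV_p(H)$. Restriction of functions is a contraction $CV_p(H)\to CV_p(G)$ by (M2). Hence $\|u_{n+1}-u_n\|_{p,*}$ does not increase when computed in $H$, and Lemma~\ref{lma:criterion} applies as before.

By Higman's embedding theorem \cite{Hig}, a countably generated group with a recursively enumerable presentation embeds into a finitely presented group. We check that $G$ has such a presentation. All choices in Section~\ref{sec:group} are made by finite searches, one level at a time, so they can be made by an algorithm. The squares of $Y$ then give a recursive presentation of $\Gamma$ on the generators $S$. Add a generator $k_{s,i}$ for each $s\in S_n$ and $1\leq i\leq j_n$, and let $\gamma k_{s,i}\gamma^{-1}$ stand for the class of $((\gamma,s),i)$ in $J$. We obtain $G$ by imposing equality of the words that stand for the same letter, and commutation of the words that stand for letters $k\sim l$. Each of these conditions is witnessed by finitely many squares of $X$, and hence by finitely many equalities in $\Gamma$. The relations are therefore recursively enumerable.
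\end{proof}

%==========================================================================
\section{Spectral synthesis and Cartan bimodules}

We finally turn to $p=2$. Here $CV_2(G)$ is the von Neumann algebra $L(G)$, its predual is the Fourier algebra $A(G)$, and $\|\cdot\|_{2,*}$ is the norm of $A(G)$ on the dense subspace $C_c(G)$; see \cite{Eym}. By the bicommutant theorem, there can be no analog of Proposition~\ref{prp:cubeBound}. However, the bound survives if we are allowed to change $\psi_P$ outside $E$.

\begin{lma}
\label{lma:p2}
Let $P$ be a top-dimensional cube in a flat. Then there is $\psi_P'\in C_c(G)$ with $\psi'_P\one_E=\psi_P$ and $\|\psi'_P\|_{A(G)}\leq2$.
\end{lma}
\begin{proof}
We use Notation~\ref{ntn:cube}. Taking $\xi$ and $\eta$ in \eqref{eq:coefficient} to be the normalized indicator function of $\{0,1\}^I$, we obtain $\varphi\in\calP_2(\ZZ^I)$ with $\varphi(k)=\frac12$ for all $k\in I$. Set $\psi'_P=2\Psi_P(\varphi,1)$, which has norm at most $2$ by Lemma~\ref{lma:Psi}.

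An element $\gamma_\sigma^{-1}y\gamma_{\sigma'}$, with $y\in\ZZ^I$, lies in $E$ if and only if there is an edge $e$ from $\gamma_\sigma$ to $\gamma_{\sigma'}$ and $y\in J_e$. Since $Q$ is convex, such an edge lies in $Q$, so $\sigma'=\sigma+\epsilon_c$ for some $c$. The only letters in the subgroup $\ZZ^I$ are those in $I$, so the condition on $y$ means that $y\in J_e\cap I=J_{Q,w_c}$. Hence $\psi'_P\one_E=\psi_P$.
\end{proof}

\begin{thm}
\label{thm:synthesis}
Let $G$, $E$ and $t$ be as in Definition~\ref{dfn:G}. There is $u\in A(G)$ that vanishes on $E$ and satisfies $\langle t,u\rangle=1$. Consequently:
\begin{enumerate}
\item The element $t\in L(G)$ is supported on $E$, but it is not in the weak*-closed span of $\lambda(E)$. Thus $E$ is not a set of spectral synthesis.
\item We have $u\notin\overline{uA(G)}$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemmas~\ref{lma:average} and~\ref{lma:p2}, there are $v_n\in C_c(G)$ with $v_n\one_E=u_{n+1}-u_n$ and $\|v_n\|_{A(G)}\leq4/n^2$. Set
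\[
u=u_{100}+\sum_{n\geq100}v_n\in A(G).
\]
For $g\in E$, we have $u(g)=\lim_nu_n(g)=0$. By Theorem~\ref{thm:bounded}, the function $t$ belongs to $L(G)$. Since it is supported on $E$, we have $\langle t,v_n\rangle=\langle t,u_{n+1}-u_n\rangle=0$ for all $n$. Hence $\langle t,u\rangle=\langle t,u_{100}\rangle=1$.

Statement (1) follows because $u$ is a normal functional that annihilates $\lambda(E)$. For (2), note that if $v\in C_c(G)$, then $uv$ is finitely supported and vanishes on $E$, so $\langle t,uv\rangle=0$. By density of $C_c(G)$, the functional $t$ vanishes on $\overline{uA(G)}$. It does not vanish at $u$.
\end{proof}

\begin{cor}
\label{cor:Cartan}
Let $G\curvearrowright(\Omega,\mu)$ be a free, ergodic, measure-preserving action on a standard probability space, for example a Bernoulli shift. Consider the Cartan subalgebra $A=L^\infty(\Omega,\mu)$ of the II$_1$ factor $M=A\rtimes G$, and let $\mathcal{S}\subseteq M$ be the weak*-closed span of $\bigcup_{g\in E}A\lambda(g)$. Then $\mathcal{S}$ is an $A$-bimodule, and there is no measurable subset $B$ of the orbit equivalence relation such that $\mathcal{S}$ is the set of all elements of $M$ supported on $B$.
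\end{cor}
\begin{proof}
The space $\mathcal{S}$ is a bimodule because each $\lambda(g)$ normalizes $A$. A set $B$ as in the statement would contain, up to a null set, the graph of every $g\in E$. Then $t\in L(G)\subseteq M$ would be supported on $B$, and would lie in $\mathcal{S}$. The trace-preserving conditional expectation $M\to L(G)$ is normal, fixes $t$, and sends $f\lambda(g)$ to $(\int f\,d\mu)\lambda(g)$. Thus $t$ would lie in the weak*-closed span of $\lambda(E)$, contradicting Theorem~\ref{thm:synthesis}.
\end{proof}

The group $G$ is built for the purpose, and our argument does not apply to the classical groups without the $p$-approximation property.

\begin{qst}
Let $p\in(1,\infty)\setminus\{2\}$. Is there a linear group $H$ with $PM_p(H)\neq CV_p(H)$? Is $\mathrm{SL}_3(\ZZ)$ such a group?
\end{qst}

\end{document}
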